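\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Tm}{\mathbb T}
\newcommand{\Em}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Optimal Relaxation in Fluid Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Lipschitz incompressible flow on a compact manifold needs time at least of order $|\log\ep|$ to relax every scalar of diffusivity $\ep$. Among flows with H\"older continuous gradient, we characterize those that attain this bound. For steady flows the condition is a logarithmic lower bound on $u\cdot\nabla-i\lambda$, a quantitative form of the criterion of Constantin, Kiselev, Ryzhik and Zlato\v s. In particular, every exponentially mixing $C^{1,\alpha}$ flow relaxes in time of order $|\log\ep|$, where the best general bound was $|\log\ep|^2$. We also show that the square cannot be removed in the Lipschitz class, by constructing a time dependent, uniformly $C^1$, exponentially mixing flow that attains it. The upper bounds rest on an estimate of the distance between the viscous and inviscid solutions by the dissipated energy alone.
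\end{abstract}

\maketitle

\section{Introduction}

Consider a scalar that diffuses on a smooth, compact, connected Riemannian manifold $M$ without boundary, while being stirred by a divergence free vector field $u$:
\begin{equation}\label{maineq}
\phi_t+u\cdot\nabla\phi-\ep\Delta\phi=0 .
\end{equation}
After a change of time, a small diffusivity $\ep$ is the same as a large flow amplitude $A=1/\ep$. The flow may depend on time, and is always assumed to be bounded in $\mathrm{Lip}(M)$ uniformly in $t\ge0$. We ask how quickly $\phi$ approaches its average, and how this can be read off from the dynamics without diffusion.

Let $H$ be the space of complex mean zero $L^2$ functions, with norm $\|\cdot\|$, and put $\|f\|_m=\|(-\Delta)^{m/2}f\|$. Let $S_{s,t}$ be the solution operator of \eqref{maineq} on $H$ from time $s$ to time $t$, and $U_{s,t}$ the unitary solution operator for $\ep=0$. The \emph{dissipation time} is
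\[
t_*(\ep)=\inf\{T:\ \|S_{s,s+T}\|\le1/2\text{ for all }s\ge0\}.
\]

Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ} proved that a steady flow is relaxation enhancing, meaning that $\ep t_*(\ep)\to0$, exactly when $u\cdot\nabla$ has no nonconstant $H^1$ eigenfunction. Their theorem has been extended to time periodic flows \cite{KSZ}, unbounded domains \cite{Z}, continuous flows \cite{Wei}, transport noise \cite{CHV} and time averages \cite{SW}. These criteria give no rate.

Rates have been derived from mixing. The flow is \emph{mixing with rate} $h$ if $h$ is nonincreasing and
\[
\|U_{s,s+t}f\|_{-1}\le h(t)\|f\|_1\qquad\text{for all }s,t\ge0\text{ and }f\in H\cap H^1 .
\]
The work of Feng and Iyer \cite{FI} and of Coti Zelati, Delgadino and Elgindi \cite{CDE} gives $t_*\le C|\log\ep|^2$ when $h$ decays exponentially, and \cite{CDE} gives $t_*\le C\ep^{-2/(2+p)}$ when $h(t)=Ct^{-p}$. On the other hand, the only general lower bound is $t_*\ge c|\log\ep|$ (see Section~\ref{prelim}). Relaxation on the time scale $|\log\ep|$ is known for contact Anosov flows \cite{TZ}, for a piecewise linear time periodic flow \cite{ELM}, and for several classes of random flows \cite{BBP,CIS,ACF}. Each of these proofs uses more about the flow than its mixing rate.

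Closest to our work is the paper of Cooperman, Iyer, Rowan and Son \cite{CIRS}. They simplify and refine the $|\log\ep|^2$ bound, and construct slowly relaxing families of mixing flows that depend on $\ep$. They leave open whether $|\log\ep|^2$ is sharp for a fixed exponentially mixing $C^1$ flow, and explain why one expects $|\log\ep|$ for sufficiently regular flows. We settle both points, as part of a characterization of the following class.

\begin{definition}
The flow $u$ is optimally relaxing if there is $C$ such that $t_*(\ep)\le C|\log\ep|$ for all small $\ep>0$.
\end{definition}

Let $P_N$ be the spectral projection of $-\Delta$ onto $[0,N^2]$. For a steady flow, and $N^2$ at least the first positive eigenvalue of $-\Delta$, set
\[
\sigma(N)=\inf\big\{\|u\cdot\nabla f-i\lambda f\|:\ \lambda\in\Rm,\ f\in H,\ \|f\|=1,\ \|f\|_1\le N\big\}.
\]
By compactness the infimum is attained, so the condition of \cite{CKRZ} says that $\sigma(N)>0$ for all $N$. Our main result is the following.

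\begin{theorem}\label{fluid}
Let $u$ be incompressible and bounded in $C^{1,\alpha}(M)$ uniformly in time, for some $\alpha>0$. Then {\rm(i)} and {\rm(ii)} below are equivalent. If $u$ is steady, they are also equivalent to {\rm(iii)}.
\begin{itemize}
\item[(i)] The flow $u$ is optimally relaxing.
\item[(ii)] There is $c>0$ such that for all large $N$, all $s\ge0$ and all $f\in H$,
\[
\max_{0\le t\le c^{-1}\log N}\|(I-P_N)U_{s,s+t}f\|\ge c\|f\| .
\]
\item[(iii)] There is $c>0$ such that $\sigma(N)\ge c/\log N$ for all large $N$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{expmix}
An exponentially mixing incompressible flow that is bounded in $C^{1,\alpha}(M)$ uniformly in time satisfies $c|\log\ep|\le t_*(\ep)\le C|\log\ep|$ for all small $\ep$.
\end{corollary}

\noindent{\it Remark.} By Sobolev embedding and interpolation with $L^2$, exponential decay of correlations for H\"older observables implies exponential mixing in our sense. So the corollary covers every smooth volume preserving exponentially mixing flow, for instance the steady flow on $\Tm^3$ recently constructed by Jiang and Zhang \cite{JZ}.
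\smallskip

One would like to have the corollary for all Lipschitz flows. This is false. In that class the exponents of \cite{CDE} are the best possible.

\begin{theorem}\label{slow}
{\rm(a)} For each $d\ge3$ there is an exponentially mixing incompressible flow $u\in C^\infty([0,\infty)\times\Tm^d)$, bounded in $C^1(\Tm^d)$ uniformly in time, such that $t_*(\ep)\ge c|\log\ep|^2$ for all small $\ep$.

{\rm(b)} Given $p,\delta>0$, for all large $d$ there is an incompressible flow on $\Tm^d$ with the same regularity which is mixing with rate $C(1+t)^{-p}$ and satisfies $t_*(\ep)\ge c\,\ep^{-2/(2+p)+\delta}$ for all small $\ep$.
\end{theorem}

Theorem~\ref{fluid} follows from general estimates that we now describe. If $u$ is only Lipschitz, put $\omega\equiv1$. If $\nabla u$ is continuous in $x$ uniformly in time, let $\omega$ instead be a concave modulus of continuity, equal to $1$ on $[1,\infty)$, such that $|\nabla u(t,x)-\nabla u(t,y)|\le C\omega(|x-y|)$ in the charts of a finite atlas. Define
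\[
\tau=\tau(\ep)=1+\big|\log\omega(\ep^{1/8})\big| .
\]
Concavity gives $\omega(r)\ge\min(r,1)$, so $1\le\tau\le1+|\log\ep|$. For $C^{1,\alpha}$ flows, $\tau$ is comparable to $|\log\ep|$. Let $L\ge1$ be an upper bound for $|\nabla u|$.

\begin{theorem}\label{general}
There is $C$ such that for all small $\ep$, all $s,T\ge0$ and all $f\in H$,
\begin{equation}\label{compare}
\|S_{s,s+T}f-U_{s,s+T}f\|^2\le C\Big(1+\frac T\tau\Big)\big(\|f\|^2-\|S_{s,s+T}f\|^2\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{rates}
Let $\ep$ be small.

{\rm(a)} If $u$ is steady, then for all $N$ as above and all $1\le t\le\tau$,
\begin{equation}\label{twosided}
\frac18\min\Big\{\frac1{\sigma(N)},\frac1{\ep N^2}\Big\}\le t_*(\ep)\le C\Big(\frac{e^{2Lt}}{\ep N^2}+\frac1{t\,\sigma(N)^2}+t\Big).
\end{equation}

{\rm(b)} If $u$ is mixing with rate $h$, and $T\ge\tau$ satisfies $h(T)\le\ep T^2/\tau$, then $t_*(\ep)\le CT^2/\tau$.
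\end{theorem}

\noindent{\it Remarks.} 1. Part (a) contains the theorem of \cite{CKRZ} for flows on $M$: take $t=1$, multiply by $\ep$, and let $\ep\to0$ and then $N\to\infty$.
\smallskip

2. For exponential mixing, part (b) with $T=C|\log\ep|$ gives
\begin{equation}\label{modulus}
t_*(\ep)\le C|\log\ep|^2/\tau(\ep).
\end{equation}
This is the upper bound in Corollary~\ref{expmix}, and it is $o(|\log\ep|^2)$ whenever $\nabla u$ has a modulus of continuity. For $h(t)=Ct^{-p}$ we get $t_*\le C\ep^{-2/(2+p)}\tau^{-p/(2+p)}$. When $\tau=1$, \eqref{compare} and part (b) are variants of estimates in \cite{CDE,CIRS}. The new point is the factor $\tau$.
\smallskip

3. The bound \eqref{modulus} is sharp for $C^{1,\alpha}$ flows and, by Theorem~\ref{slow}, for Lipschitz flows. We do not know whether it is sharp for the moduli in between, or whether the flows of Theorem~\ref{slow} can be made steady or two dimensional.
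\smallskip

We prove Theorem~\ref{general} in Section~\ref{abs}, Theorems~\ref{rates} and~\ref{fluid} in Section~\ref{flows}, and Theorem~\ref{slow} in Section~\ref{flowex}.

\section{Preliminaries}\label{prelim}

The constants $C,c>0$ may change from line to line. They may depend on $M$, on the bounds for $u$ and on the constants in the hypotheses, but not on $\ep$, $N$, the times or the data. Solutions of \eqref{maineq} obey the energy identity
\begin{equation}\label{dissip}
\|\phi(s)\|^2-\|\phi(t)\|^2=2\ep\int_s^t\|\phi(\nu)\|_1^2\,d\nu .
\end{equation}
We call this quantity the \emph{loss} of $\phi$ on $[s,t]$. If $\|S_{s,s+T}\|^2\le1-\delta$ for all $s$, then iteration gives $t_*\le CT/\delta$.

\begin{lemma}\label{basic}
For $|m|\le1$ and $t\ge0$,
\begin{gather}
\|U_{s,s+t}^{\pm1}f\|_m\le e^{|m|Lt}\|f\|_m,\label{growth}\\
\|S_{s,s+t}f-U_{s,s+t}f\|^2\le\ep e^{2Lt}\|f\|_1^2.\label{crude}
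\end{gather}
\end{lemma}

\begin{proof}
The flow maps preserve volume and are bi-Lipschitz with constant $e^{Lt}$. This gives \eqref{growth} for $m=1$, and the other cases follow by duality and interpolation. As in \cite[Lemma 2.4]{CKRZ}, the viscous and inviscid solutions $\phi,\phi^0$ satisfy
\[
\tfrac d{dt}\|\phi-\phi^0\|^2\le2\ep\big(\|\phi\|_1\|\phi^0\|_1-\|\phi\|_1^2\big)\le\tfrac\ep2\|\phi^0\|_1^2,
\]
and \eqref{crude} follows from \eqref{growth}.
\end{proof}

Applying \eqref{crude} to a fixed smooth $f$, we obtain the known bound $t_*\ge c|\log\ep|$. For steady flows we will also use a theorem of Wei.

\begin{theorem}[{\cite[Theorem 1.3]{Wei}}]\label{wei}
Let $\mathcal L$ be an m-accretive operator on a Hilbert space, and let $\Psi$ be the infimum of $\|(\mathcal L-i\lambda)f\|$ over $\lambda\in\Rm$ and unit vectors $f\in D(\mathcal L)$. Then $\|e^{-t\mathcal L}\|\le e^{\pi/2-t\Psi}$ for all $t\ge0$.
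\end{theorem}

\section{The Comparison Estimate}\label{abs}

The idea behind Theorem~\ref{general} is as follows. In Lagrangian coordinates, \eqref{maineq} is a heat equation with variable coefficients. If the coefficients depended on time only, each Fourier mode would be multiplied by a number $q\in[0,1]$, and \eqref{compare} would reduce to $(1-q)^2\le1-q^2$, however large $T$ is. We show that for times up to $c\tau$ the coefficients can be frozen on small cubes, and then transfer the constant coefficient inequality by duality. Lagrangian coordinates and the time averaged Laplacian have been used in the study of coherent structures over a fixed time interval \cite{Fr,KS}. Here the interval must grow as $\ep\to0$.

We may take $s=0$ and $f$ real. Let $\Phi_t$ be the flow map, $\phi(t)=S_{0,t}f$ and $g(t)=\phi(t)\circ\Phi_t$. Fix a finite atlas of smooth charts in which the Riemannian volume is Lebesgue measure. (To get such a chart, replace the first coordinate by an antiderivative of the volume density.) In these charts $g$ is a weak solution of
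\begin{equation}\label{lagr}
g_t=\ep\dv(a_t\nabla g),\qquad C^{-1}e^{-2Lt}I\le a_t(x)\le Ce^{2Lt}I,
\end{equation}
where $a_t^{-1}$ is the matrix of the pullback of the metric by $\Phi_t$. This follows by testing \eqref{maineq} with functions of the form $\zeta\circ\Phi_t^{-1}$. The loss on $[0,T]$ is
\[
D=2\ep\int_0^T\!\!\int_M a_t\nabla g\cdot\nabla g .
\]
Put $R=\ep^{1/8}$. For small $\ep$ we can cover $M$ by coordinate cubes $Q$ of side $R$, so that the tripled cubes $3Q$ lie in their charts and have bounded overlap.

\begin{lemma}\label{freeze}
There are $c_0>0$ and $K$, independent of $\ep$, such that for each $Q$ one can find symmetric matrices $b_t$, independent of $x$, with
\[
K^{-1}b_t\le a_t(x)\le Kb_t\qquad\text{for a.e. }x\in3Q,\quad0\le t\le c_0\tau .
\]
\end{lemma}

\begin{proof}
If $\omega\equiv1$, then $\tau=1$ and we take $b_t=I$. Otherwise, embed $M$ isometrically in a Euclidean space, and extend $u$ using the nearest point projection and a cutoff. The gradient of the extension has modulus of continuity $C\omega$. Since $\omega(\nu r)\le\nu\omega(r)$ for $\nu\ge1$, Gronwall's lemma applied to the linearized flow gives
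\[
|D\Phi_t(x)-D\Phi_t(y)|\le Ce^{Ct}\omega(|x-y|).
\]
So the oscillation of $a_t^{-1}$ on $3Q$ is at most $Ce^{Ct}\omega(R)$. Together with the bounds in \eqref{lagr}, this gives, with a larger $C$,
\[
a_t^{-1}(x)\le\big(1+Ce^{Ct}\omega(R)\big)a_t^{-1}(y),\qquad x,y\in3Q .
\]
If $Cc_0\le1$ and $t\le c_0\tau$, then $e^{Ct}\omega(R)\le e^\tau\omega(R)=e$. We take for $b_t$ the value of $a_t$ at the center of $Q$.
\end{proof}

\begin{lemma}\label{local}
Let $T\le c_0\tau$ and $D_Q=\ep\int_0^T\int_{3Q}a_t\nabla g\cdot\nabla g$. Then
\[
\|g(T)-g(0)\|_{L^2(Q)}\le CD_Q^{1/2}+C\ep e^{2LT}R^{-2}\int_0^T\|g(t)\|_{H^1(3Q)}\,dt .
\]
\end{lemma}

\begin{proof}
Take a real $\psi\in C_c^\infty(Q)$ with $\|\psi\|_{L^2}=1$. Let $E(t,t')$ be the Fourier multiplier on $\Rm^d$, $d=\dim M$, with symbol $\exp(-\ep\int_t^{t'}b_\nu\xi\cdot\xi\,d\nu)$. Set
\[
\psi_1(t)=E(0,t)\psi,\qquad\psi_2(t)=E(t,T)\psi,\qquad\psi_3=E(0,T)\psi .
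\]
These functions have $L^2$ norm at most one. Moreover,
\begin{equation}\label{testen}
\ep\int_0^T\!\!\int_{\Rm^d}b_t\nabla\psi_i\cdot\nabla\psi_i\le\frac12,\qquad i=1,2,3 .
\end{equation}
Indeed, by Plancherel's theorem this follows from $\int_0^\infty e^{-2x}dx=1/2$ for $i=1,2$, and from $xe^{-2x}\le1/2$ for $i=3$. Now let $\zeta=\psi_1+\psi_2-\psi_3$ and $\vartheta=\psi_1-\psi_2$. The point of this choice is that
\[
\zeta(0)=\zeta(T)=\psi,\qquad\zeta_t=\ep\dv(b_t\nabla\vartheta).
\]
Choose $\chi\in C_c^\infty(3Q)$ with $\chi=1$ on $Q$ and $|\nabla^j\chi|\le CR^{-j}$ for $j\le2$. Testing \eqref{lagr} with $\chi\zeta$ and integrating by parts, we obtain
\begin{align*}
\int(g(T)-g(0))\psi={}&-\ep\int_0^T\!\!\int\chi\,\big(a_t\nabla g\cdot\nabla\zeta+b_t\nabla g\cdot\nabla\vartheta\big)\\
&+\ep\int_0^T\!\!\int\big(\vartheta\dv(g\,b_t\nabla\chi)-\zeta\,a_t\nabla g\cdot\nabla\chi\big).
\end{align*}
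By the Cauchy--Schwarz inequality, Lemma~\ref{freeze} and \eqref{testen}, the first term is at most $CD_Q^{1/2}$ in absolute value. In the second, $\zeta$ and $\vartheta$ are not differentiated, $b_t$ is independent of $x$, and $|a_t|+|b_t|\le Ce^{2LT}$. It is therefore bounded by the last term in the statement. We finish by taking the supremum over $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
First let $T\le c_0\tau$. Since $g$ has mean zero, the Poincar\'e inequality and \eqref{lagr} give $\ep\int_0^T\|g\|^2_{H^1(M)}dt\le Ce^{2LT}D$. Squaring the estimate of Lemma~\ref{local} and summing over the cubes, we get
\[
\|S_{0,T}f-U_{0,T}f\|^2=\|g(T)-g(0)\|^2\le C\big(1+\ep R^{-4}Te^{6LT}\big)D .
\]
Here $\ep R^{-4}=\ep^{1/2}$ and $T\le c_0(1+|\log\ep|)$. After decreasing $c_0$, the right hand side is at most $CD$.

For general $T$, choose $0=t_0<\dots<t_n=T$ with gaps at most $c_0\tau$ and $n\le1+T/(c_0\tau)$. Let $D_j$ be the loss on $[t_{j-1},t_j]$. Then
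\[
S_{0,T}f-U_{0,T}f=\sum_{j=1}^nU_{t_j,T}\big(S_{t_{j-1},t_j}-U_{t_{j-1},t_j}\big)\phi(t_{j-1}).
\]
The norm of this sum is at most $C\sum_jD_j^{1/2}\le C(nD)^{1/2}$, which is \eqref{compare}.
\end{proof}

\section{The Fluid Flow Theorems}\label{flows}

\begin{proof}[Proof of Theorem~\ref{rates}{\rm(a)}]
Write $S_t=S_{0,t}$ and $U_t=U_{0,t}$. The lower bound is the easy direction, and follows the corresponding argument in \cite{CKRZ}. Let $f,\lambda$ attain $\sigma(N)$ and let $\phi(t)=S_tf$. Then
\[
\Big|\frac d{dt}\big(e^{i\lambda t}\langle\phi(t),f\rangle\big)\Big|\le\sigma(N)+\ep N\|\phi(t)\|_1 .
\]
Integrating up to $t_*$ and using \eqref{dissip}, we find $1/2\le\sigma(N)t_*+N(\ep t_*/2)^{1/2}$. One of the two terms is at least $1/4$, and the bound follows.

For the upper bound we turn a slowly decaying viscous mode into an approximate eigenfunction of $u\cdot\nabla$. The operator $\mathcal L=u\cdot\nabla-\ep\Delta$ is m-accretive on $H$, and Theorem~\ref{wei} gives $\Psi<\delta:=3/t_*$. Thus there are $\lambda\in\Rm$ and a unit vector $f$ with $\|(\mathcal L-i\lambda)f\|\le\delta$. Taking the inner product with $f$, and using that $S_\nu$ is a contraction, we get
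\[
\ep\|f\|_1^2\le\delta,\qquad\|e^{i\lambda\nu}S_\nu f-f\|\le\delta\nu,\qquad1-\|S_\nu f\|^2\le2\delta\nu .
\]
We may assume that $\delta t$ is smaller than a fixed small constant, since otherwise $t_*\le Ct$. As $t\le\tau$, Theorem~\ref{general} then yields
\[
\|e^{i\lambda\nu}U_\nu f-f\|\le C(\delta t)^{1/2}\le1/2,\qquad0\le\nu\le t .
\]
Let $g=t^{-1}\int_0^te^{i\lambda\nu}U_\nu f\,d\nu$. Then $\|g\|\ge1/2$, and $\|g\|_1\le e^{Lt}(\delta/\ep)^{1/2}$ by \eqref{growth}. Also,
\[
\|u\cdot\nabla g-i\lambda g\|=t^{-1}\|e^{i\lambda t}U_tf-f\|\le C(\delta/t)^{1/2}.
\]
If $\|g\|_1>N\|g\|$, we conclude that $t_*\le12e^{2Lt}/(\ep N^2)$. Otherwise $\sigma(N)\le C(\delta/t)^{1/2}$, that is, $t_*\le C/(t\sigma(N)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rates}{\rm(b)}]
Let $\|\phi(s)\|=1$ and let $D$ be the loss on $[s,s+3T]$. By \eqref{dissip} there are $t_1\in[s,s+T]$ and $t_2\in[s+2T,s+3T]$ with $\|\phi(t_i)\|_1^2\le D/(2\ep T)$. Theorem~\ref{general} and the mixing estimate give
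\begin{align*}
1-D\le\|\phi(t_2)\|^2&\le|\langle U_{t_1,t_2}\phi(t_1),\phi(t_2)\rangle|+\|\phi(t_2)-U_{t_1,t_2}\phi(t_1)\|\\
&\le\frac{h(T)D}{2\ep T}+C\Big(\frac{DT}\tau\Big)^{1/2}\le\frac{DT}{2\tau}+C\Big(\frac{DT}\tau\Big)^{1/2}.
\end{align*}
Hence $D\ge c\tau/T$, and so $t_*\le CT^2/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fluid}]
Now $\tau$ is comparable to $|\log\ep|$. For a steady flow, (i) implies (iii) by the lower bound in \eqref{twosided} with $\ep=N^{-3}$. Conversely, (iii) implies (i) by the upper bound with $t=\tau$ and $N=\ep^{-1/2}e^{L\tau}$, since then $\log N\le C|\log\ep|$.

Assume (ii), and put $N=\ep^{-1/2}$ and $T=1+c^{-1}\log N\le C\tau$. Let $\phi(s)=f$ with $\|f\|=1$, and let $D$ be the loss on $[s,s+T]$. Take $t\in[s,s+T-1]$ with $\|(I-P_N)U_{s,t}f\|\ge c$, and then $t'\in[t,t+1]$ with $\ep\|\phi(t')\|_1^2\le D$. The function $g=U_{t,t'}^{-1}\phi(t')$ satisfies $\|g\|_1\le e^LND^{1/2}$. By Theorem~\ref{general},
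\[
\|g-U_{s,t}f\|=\|\phi(t')-U_{s,t'}f\|\le CD^{1/2}.
\]
Thus $c\le N^{-1}\|g\|_1+CD^{1/2}\le CD^{1/2}$. The loss is bounded below, and (i) follows.

Finally, assume $t_*(\ep)\le C_0|\log\ep|$, and let $\ep=N^{-4}$ and $n=\lceil8C_0L\rceil$. Divide $[s,s+t_*]$ by points $t_0,\dots,t_n$ into equal intervals, each of length at most $(\log N)/(2L)$. Let $c=\min\{1/(4C_0),1/(8n)\}$, and suppose that the inequality in (ii) fails for a unit vector $f$. We write
\[
S_{s,t_n}f-U_{s,t_n}f=\sum_{j=1}^nS_{t_j,t_n}\big(S_{t_{j-1},t_j}-U_{t_{j-1},t_j}\big)f_j,\qquad f_j=U_{s,t_{j-1}}f .
\]
The part $(I-P_N)f_j$ contributes at most $2c$ to the norm of the $j$-th term. By \eqref{crude}, the part $P_Nf_j$ contributes at most $N^{-1/2}$. The left hand side has norm at least $1/2$, so $1/2\le1/4+nN^{-1/2}$. This is impossible for large $N$.
\end{proof}

\section{Examples of Mixing Flows With Slow Relaxation}\label{flowex}

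We first outline the construction for Theorem~\ref{slow}. We take a random mixing flow and modify it so that it carries a ball of radius $\ell$ rigidly. A blob of scalar placed in the ball survives for a long time, but the ball obstructs mixing. To remove the obstruction we use a field that oscillates on the scale $\ell/T$ and sweeps every fluid particle out of the ball in time $T$. When $\ep$ is about $(\ell/T)^2$, the diffusing blob hardly feels this field. This lets us move the blob to a random new position by a flow whose inviscid solution operator does not depend on that position. A given particle is then unlikely to be caught in the new ball, and mixing is restored.

We work on $\Tm^d=(\Rm/2\pi\mathbb Z)^d$, $d\ge3$, with normalized measure. We write $\|W\|_{1\to-1}$ for the norm of an operator from $H^1$ to $H^{-1}$ on mean zero functions. For a unitary operator $W$ on $H$ and $0\le\beta\le1$, put
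\[
[W]_\beta^2=\sum_{k\ne0}|k|^{-2d}\|We^{ik\cdot x}\|_{-\beta}^2 .
\]
Then $\|Wf\|_{-\beta}\le[W]_\beta\|f\|_d$, and interpolation with $L^2$ gives
\begin{equation}\label{hs}
\|W\|_{1\to-1}\le[W]_\beta^{1/d}.
\end{equation}
Below, $m\le n$ are nonnegative integers.

The background flow consists of random sine shears of the kind introduced by Pierrehumbert. Property (b) below is a form of the negative regularity mixing of Bedrossian, Flynn and Punshon-Smith \cite{BFP}. We give a direct proof, because we need (a) to hold at the same time.

\begin{lemma}\label{base}
There are $\gamma>0$, $\beta_0\in(0,1/2)$ and a random smooth incompressible flow $v$, vanishing near integer times and with a deterministic bound in $C^2(\Tm^d)$, whose transport operators $V_{m,n}$ have the following properties.
\begin{itemize}
\item[(a)] For every realization, $\|V_{m,n}\|_{1\to-1}\le Ce^{-\gamma(n-m)}$.
\item[(b)] Conditionally on the flow up to time $n$, $\Em\|V_{n,n+1}f\|_{-\beta}^2\le e^{-2\gamma\beta}\|f\|_{-\beta}^2$ for all $f\in H$ and $0\le\beta\le\beta_0$.
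\end{itemize}
\end{lemma}

\begin{proof}
Consider the shear $x\mapsto x+a\sin(x_j+\theta)e_i$. Here $a\ge1$ is fixed, $i\in\{1,\dots,d\}$ and $\theta\in[0,2\pi]$ are uniform and independent, and $j=i+1$ modulo $d$. Let $W$ be its transport operator. Expanding in Bessel functions and averaging in $\theta$, we get
\[
\Em\|Wf\|_{-\beta}^2=\sum_{k\ne0}|\hat f(k)|^2\,\Em|k'|^{-2\beta},\qquad k'=k+\varkappa e_j,
\]
where, given $i$, the random integer $\varkappa$ takes the value $q$ with probability $J_q(z)^2$, $z=a|k_i|$.

Fix $i$. We claim that, with $C_0$ independent of $a$ and $k$,
\begin{equation}\label{onestep}
\Em|k'|^{-1/5}\le C_0\max(|k|,z)^{-1/5}.
\end{equation}
If $k_i=0$, then $k'=k$, so let $k_i\ne0$. The variable $\varkappa$ has second moment $z^2/2$ and characteristic function $J_0(2z\sin(t/2))$, and $|J_0(x)|\le|x|^{-1/2}$. By Esseen's concentration inequality, for $\rho\ge1$,
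\[
\sup_y\Pm(|\varkappa-y|\le\rho)\le C\rho\int_{|t|\le1/\rho}|J_0(2z\sin(t/2))|\,dt\le C(\rho/z)^{1/2}.
\]
Since $|k'|\ge\max(1,|k_j+\varkappa|)$, it follows that $\Em|k'|^{-2/5}\le Cz^{-2/5}$. This proves \eqref{onestep} when $z\ge|k|$. When $z<|k|$, we have $\Pm(|k'|<|k|/2)\le2z^2/|k|^2$, and the Cauchy--Schwarz inequality gives
\[
\Em|k'|^{-1/5}\le2|k|^{-1/5}+C(z/|k|)z^{-1/5}\le C|k|^{-1/5}.
\]

At least one index has $|k_i|\ge|k|/\sqrt d$. Averaging in $i$ as well, we deduce from \eqref{onestep} and Jensen's inequality that
\[
|k|^{2\beta}\,\Em|k'|^{-2\beta}\le C_0^{10\beta}\Big(1-\frac1d+\frac1d\big(a/\sqrt d\big)^{-2\beta}\Big),\qquad0\le\beta\le\frac1{10}.
\]
The right hand side equals one at $\beta=0$, and has negative derivative there if $a$ is large. So it is less than one at some $\beta_0$. Composing a fixed number of independent shears, we obtain a random \emph{step} $W$ with $\Em\|Wf\|^2_{-\beta_0}\le\frac1{16}\|f\|^2_{-\beta_0}$. Each step is generated in unit time by a smooth flow vanishing near the endpoints.

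We choose the steps inductively, using the potential
\[
\Pi_n=\sum_{m=0}^n2^{n-m}[V_{m,n}]_{\beta_0}^2,\qquad\Pi_0=[I]^2_{\beta_0}=:C_1 .
\]
Suppose that $\Pi_n\le8C_1$. An independent new step would give $\Em\Pi_{n+1}\le C_1+\Pi_n/8\le2C_1$. Hence the event $\Pi_{n+1}\le8C_1$ has probability at least $3/4$, and we draw the new step conditioned on it. Then $\Pi_n\le8C_1$ for all $n$, and \eqref{hs} gives (a). The conditioning increases the constant $1/16$ to at most $1/12$. This is (b) for $\beta=\beta_0$, and interpolation with $\beta=0$ gives the other values.
\end{proof}

We next need to localize incompressible fields. Write $y\wedge y'=y\otimes y'-y'\otimes y$, and take the divergence of a matrix row by row. Let $B_\rho$ be the ball of radius $\rho$ about the origin, and fix $\chi\in C_c^\infty(B_2)$ equal to one on $B_1$. For a smooth divergence free field $w$ on $B_{2\rho}$, put
\[
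w_\rho=\dv\Big(\chi(y/\rho)\int_0^1\nu^{d-2}\,w(\nu y)\wedge y\,d\nu\Big).
\]
The integral is an antisymmetric matrix with divergence $w$. So $w_\rho$ is divergence free, equals $w$ on $B_\rho$, is supported in $B_{2\rho}$, and
\[
\|\nabla w_\rho\|_\infty\le C\big(\rho^{-1}\|w\|_\infty+\|\nabla w\|_\infty+\rho\|\nabla^2w\|_\infty\big).
\]
We use this in two ways.
\begin{itemize}
\item If $X(t)$ is a trajectory of $v$, let $w(y)=v(t,X+y)-v(t,X)$ and $v^{X,\rho}=v-w_\rho(x-X)$. This flow equals $\dot X$ on $X+B_\rho$, equals $v$ outside $X+B_{2\rho}$, and has Lipschitz constant at most $C$.
\item Given a path $Y(t)$ and a radius $\rho(t)$, let $w$ be the constant field $\dot Y$. We say that $w_\rho(y-Y)$ \emph{carries} the ball $Y+B_\rho$. Its Lipschitz constant is at most $C|\dot Y|/\rho$.
\end{itemize}

Fix $\eta\in(0,1/4]$. Let $\ell$ be small, let $T$ be an integer, and define $r$ and $\mu$, so that
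\begin{equation}\label{param}
|\log\ell|\le T\le\ell^{-\eta d/4},\qquad r=\ell^{1-\eta},\qquad\mu=\ell/T .
\end{equation}
From now on, constants may depend on $d$ and $\eta$, but not on $\ell$ or $T$. Write $y=(y',y_d)$ and $y_*=10\ell e_d$. We define three maps, each generated by a flow supported in $B_{2r}$ with Lipschitz constant at most $C$. Time is reparametrized on each unit interval so that these flows vanish near integer times.
\smallskip

{\it The map $G$.} In time $1$, carry a ball of radius $\ell$ along the segment from $0$ to $y_*$. The flow is supported in $B_{12\ell}$.
\smallskip

{\it The map $F_\xi$,} for $\xi\in re_d+B_{r/10}$. In time $T$, carry a ball with center $Y$ and radius $|Y|/10\ge\ell$ along the segment from $y_*$ to $\xi$, with $|\dot Y|\le C|Y|$. This is possible because $T\ge|\log\ell|$. On the segment $|Y'|\le Y_d/9$, so the flow is supported in the cone $\{|y'|\le y_d\}$ and vanishes on $B_\ell$.
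\smallskip

{\it The map $Z$.} For time $T$, run the field $\dv\mathcal B$, where
\[
\mathcal B=30\mu^2\chi\Big(\frac y{50\ell}\Big)\Big(\sin\frac{y_d}\mu\,e_1-\cos\frac{y_d}\mu\,e_2\Big)\wedge e_d .
\]
On $B_{50\ell}$ this field equals $30\mu\,(\cos(y_d/\mu)e_1+\sin(y_d/\mu)e_2)$. Thus $Z^{-1}$ moves each point of $B_{12\ell}$ by exactly $30\ell$ in a direction orthogonal to $e_d$. In particular, $Z^{-1}(B_{12\ell})$ is disjoint from the cone.
\smallskip

Let $w^\xi$ be the flow that performs $F_\xi^{-1},Z,G,Z^{-1},F_\xi$ in this order, in total time $4T+1$. The map $Z^{-1}GZ$ is supported in $Z^{-1}(B_{12\ell})$, and maps with disjoint supports commute. Therefore the map generated by $w^\xi$ is
\begin{equation}\label{commute}
F_\xi Z^{-1}GZF_\xi^{-1}=Z^{-1}GZ,
\end{equation}
which does not depend on $\xi$.

A \emph{block} starts at an integer time with a marked point $X$, which moves with $v$. We draw $\xi$ uniformly from $re_d+B_{r/10}$, independently of $v$ and of all other draws. The block has two stages.
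\begin{itemize}
\item In the \emph{transfer stage}, of length $4T+1$, we set $u=v^{X,2r}+w^\xi(t,x-X)$, with $w^\xi$ started at the beginning of the stage. At its end the mark is moved from $X$ to $X+\xi$.
\item In the \emph{mixing stage}, of length $KT$, we set $u=v^{X,\ell}$, where $X$ is now the trajectory of the new marked point. The integer $K$ is chosen below.
\end{itemize}
A \emph{window} consists of $T$ consecutive blocks, with the mark initially at the origin. Outside the window we set $u=v$. The flow $u$ is smooth, and its $C^1(\Tm^d)$ norm is bounded independently of $\ell$, $T$ and $K$. Let $L$ bound the gradients of $u$ and $v$. In the transfer stage the ball $X+B_{2r}$ moves with the fluid, and $u$ is independent of $\xi$ outside it. By \eqref{commute}, the transport operator of this stage does not depend on $\xi$.

The next proof uses the fact that a field with antisymmetric potential of size $O(\ep)$ has little effect on a diffusing scalar. This fact is also the basis of the examples in \cite{CIRS}.

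\begin{lemma}\label{survive}
Fix $C_2\ge1$. If $\mu^2/C_2\le\ep\le\mu^2$, then any flow that coincides with $u$ in the window has $t_*(\ep)\ge cT^2$, where $c>0$ may depend on $C_2$.
\end{lemma}

\begin{proof}
Define $Y(t)$ in a transfer stage as follows. It is $0$ during $F_\xi^{-1}$ and $Z$, follows the carried ball to $y_*$ during $G$, rests during $Z^{-1}$, and follows the carried ball to $\xi$ during $F_\xi$. Put $Y=0$ in the mixing stages. Then $X+Y$ is a continuous path. Let
\[
\zeta(t,x)=\ell^{-d/2}\psi\big((x-X(t)-Y(t))/\ell\big),
\]
where $\psi\in C_c^\infty(B_1)$ is real, has mean zero, and is normalized so that $\|\zeta\|=1$. Then $\|\zeta\|_1\le C/\ell$. By construction, $\zeta_t+u\cdot\nabla\zeta$ vanishes except during $Z^{\pm1}$. There it equals $(\dv\mathcal B)(x-X)\cdot\nabla\zeta$ times a bounded function of $t$.

Let $\phi$ solve \eqref{maineq} and equal $\zeta$ at the start of the window. Since $\mathcal B$ is antisymmetric,
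\[
\Big|\int\phi\,(\dv\mathcal B)\cdot\nabla\zeta\Big|=\Big|\int\mathcal B\nabla\phi\cdot\nabla\zeta\Big|\le C\mu^2\|\phi\|_1\|\zeta\|_1 .
\]
Hence $|\frac d{dt}\langle\phi,\zeta\rangle|\le C(\ep+\mu^2)\ell^{-1}\|\phi\|_1$. The window is longer than $T^2$. By \eqref{dissip}, after time $t\le T^2$ we have
\[
\|\phi\|\ge\langle\phi,\zeta\rangle\ge1-C\mu^2\ell^{-1}(t/\ep)^{1/2}\ge1-Ct^{1/2}/T .
\]
This exceeds $1/2$ for $t\le cT^2$.
\end{proof}

It remains to see that $u$ still mixes. The proof of part (b) below is a stability argument for negative regularity mixing; see \cite{ACF} for related results.

\begin{lemma}\label{stillmix}
There are $K$, $c_1>0$ and $C_3$ such that the following holds for small $\ell$, wherever the window is placed.
\begin{itemize}
\item[(a)] For every realization, $\|U_{m,n}\|_{1\to-1}\le Ce^{-\gamma(n-m)}+C(n-m)^{2/d}r^2$.
\item[(b)] With probability at least $1-\ell$, we have $\|U_{m,n}\|_{1\to-1}\le\ell^{c_1(n-m)/T}$ for all intervals $[m,n]$ that meet the window and have length at least $C_3T$.
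\end{itemize}
\end{lemma}

\begin{proof}
On each interval $(k,k+1)$, $k$ an integer, $u$ differs from $v$ only in $X+B_{4r}$, where $X$ is a trajectory of $v$. A trajectory of $v$ that meets this ball was within $Cr$ of $X$ at time $k$. So the flow maps of $u$ and $v$ from time $m$ to time $n$ agree outside a set $\Sigma$ of measure at most $C(n-m)r^d$. With $q=2d/(d-2)$, the H\"older and Sobolev inequalities give
\[
|\langle(U_{m,n}-V_{m,n})f,g\rangle|\le2|\Sigma|^{2/d}\|f\|_{L^q}\|g\|_{L^q}\le C(n-m)^{2/d}r^2\|f\|_1\|g\|_1 .
\]
Together with Lemma~\ref{base}(a), this proves (a).

For (b), consider one block and condition on everything before it. Write the transport operator of its mixing stage as $V+\mathcal E_\xi$, where $V$ is that of $v$. Fix $v$ for the moment. Let $\Phi_k$ be its flow map over the first $k$ units of the mixing stage, and let $X$ be the marked point just before the jump. As above, the flow maps of $u$ and $v$ over this stage agree outside
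\[
\Sigma_\xi=\{x:\ \mathrm{dist}(\Phi_k(x),\Phi_k(X+\xi))\le C\ell\text{ for some integer }0\le k<KT\}.
\]
Thus $\|\mathcal E_\xi f\|\le2\|\mathbf 1_{\Sigma_\xi}f\|$. Since $\Phi_k$ preserves volume, \eqref{param} gives, for each $x$ and small $\ell$,
\[
\Pm_\xi(x\in\Sigma_\xi)\le CKT(\ell/r)^d\le\ell^\eta/4 .
\]
Therefore $\Em_\xi\|\mathcal E_\xi f\|^2\le\ell^\eta\|f\|^2$. Also $\|\mathcal E_\xi f\|_{-1}\le2e^{LKT}\|f\|_{-1}$ by \eqref{growth}. Interpolating, we get
\[
\big(\Em_\xi\|\mathcal E_\xi f\|^2_{-\beta}\big)^{1/2}\le2\ell^{\eta/4}e^{\beta LKT}\|f\|_{-\beta},\qquad0\le\beta\le\beta_0 .
\]
The operator of the transfer stage has norm at most $e^{5\beta LT}$ on $H^{-\beta}$. It depends neither on $\xi$ nor on the later steps of $v$, so we may apply the last estimate and Lemma~\ref{base}(b) to its output. For the operator $W$ of the whole block this gives
\begin{equation}\label{block}
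\big(\Em\|Wf\|_{-\beta}^2\big)^{1/2}\le e^{5\beta LT}\big(e^{-\gamma\beta KT}+2\ell^{\eta/4}e^{\beta LKT}\big)\|f\|_{-\beta}.
\end{equation}
Choose $K$ with $\gamma K\ge5L+2$, then $c_2\in(0,\beta_0]$ with $c_2(LK+5L+2)\le\eta/4$, and put $\beta=c_2|\log\ell|/T$. Then $\beta\le\beta_0$ and $e^{-\beta T}=\ell^{c_2}$. For small $\ell$, the factor in \eqref{block} is at most $3e^{-2\beta T}\le e^{-\beta T}$.

Any interval $[m,n]$ is made of unit steps outside the window, complete blocks, and at most two incomplete blocks. We condition successively, and apply Lemma~\ref{base}(b), \eqref{block} and \eqref{growth} to the three kinds of pieces. A block has length at most $(K+5)T$, so
\[
\Em[U_{m,n}]_\beta^2\le C\exp\big(C\beta T-c\beta(n-m)\big).
\]
If $C_3$ is large and $n-m\ge C_3T$, this is at most $\ell^{2c_3(n-m)/T}$, with $c_3>0$ independent of $C_3$. By Markov's inequality, $[U_{m,n}]^2_\beta\le\ell^{c_3(n-m)/T}$ outside an event of probability $\ell^{c_3(n-m)/T}$. At most $j+CT^2$ intervals of length $j$ meet the window, and
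\[
\sum_{j\ge C_3T}(j+CT^2)\,\ell^{c_3j/T}\le CC_3T^3\ell^{c_3C_3}.
\]
By \eqref{param}, this is at most $\ell$ if $C_3$ is large and $\ell$ is small. Now \eqref{hs} gives (b) with $c_1=c_3/(2d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slow}]
We may assume that $c_1C_3\ge8$. Let $\ell_j=2^{-j}$ for $j\ge j_0$, with $j_0$ large, and let $T_j$ satisfy \eqref{param}; we specify $T_j$ below. Place the corresponding windows on disjoint deterministic intervals $[a_j,b_j]$, choosing $a_j$ large in terms of $b_{j-1}$, $\ell_j$ and $T_j$. Let $u^{(j)}$ be the flow with the $j$-th window only, all of these being built from the same $v$. Since $\sum_j\ell_j<1$, there is a realization for which Lemma~\ref{stillmix}(b) holds for every $j$. Fix it, and let $u=u^{(j)}$ on $[a_j,b_j]$ and $u=v$ elsewhere.

By \eqref{growth}, it is enough to check the mixing rate between integer times. Intervals that meet no window are covered by Lemma~\ref{base}(a). Otherwise let $j$ be the last window that $[m,n]$ meets, and write $\ell=\ell_j$, $T=T_j$ and $x=(n-m)/T$. We claim that
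\begin{equation}\label{final}
\|U_{m,n}\|_{1\to-1}\le\begin{cases}Ce^{-\gamma(n-m)}+C\ell^{2-3\eta},&x<C_3,\\ \ell^{c_1x/2},&x\ge C_3 .\end{cases}
\end{equation}
If $j=j_0$ or $m\ge b_{j-1}$, this follows from Lemma~\ref{stillmix}, because $T^{2/d}r^2\le\ell^{2-3\eta}$. If $m<b_{j-1}$, we use \eqref{growth} on $[m,b_{j-1}]$ and Lemma~\ref{stillmix}(b) on $[b_{j-1},n]$. Since $n\ge a_j$ and $a_j$ is large, we have $x\ge C_3$ and
\[
\|U_{m,n}\|_{1\to-1}\le e^{Lb_{j-1}}\ell^{c_1(n-b_{j-1})/T}\le\ell^{c_1n/(2T)}\le\ell^{c_1x/2}.
\]

For part (a), take $\eta=1/4$ and $T_j=\lceil|\log\ell_j|\rceil$. Then $\ell\le e^{-T/2}$, so both lines of \eqref{final} are at most $Ce^{-c(n-m)}$, with constants independent of $j$. Thus $u$ is exponentially mixing. Each small $\ep$ lies in an interval $[\mu_{j+1}^2,\mu_j^2]$, where $\mu_j=\ell_j/T_j$, and the ratios $\mu_j/\mu_{j+1}$ are bounded. Lemma~\ref{survive} gives $t_*(\ep)\ge cT_j^2\ge c|\log\ep|^2$.

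For part (b), take $T_j=\lceil\ell_j^{-(2-3\eta)/p}\rceil$ and $d\ge\max\{3,16/(p\eta)\}$, so that \eqref{param} holds. Then $\ell^{2-3\eta}\le CT^{-p}$, and the first line of \eqref{final} is at most $C(1+n-m)^{-p}$. The second is at most
\[
\ell^2\,2^{-c_1x/4}\le CT^{-p}x^{-p}=C(n-m)^{-p}.
\]
So $u$ is mixing with rate $C(1+t)^{-p}$. Now $\mu_j^2$ is comparable to $T_j^{-2-p'}$, where $p'=2p/(2-3\eta)$. As before, Lemma~\ref{survive} gives $t_*(\ep)\ge c\,\ep^{-2/(2+p')}$ for all small $\ep$. Taking $\eta$ small in terms of $p$ and $\delta$ completes the proof.
\end{proof}

\end{document}
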